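\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\TT{{\mathcal T}}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Phase tropical varieties in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Viro conjectured that a phase tropical hypersurface is homeomorphic to the complex hypersurface from which it arises, and Kerr and Zharkov proved this. We prove the corresponding statement in every codimension, for all families with smooth tropicalization and for generic complete intersections. The homeomorphism comes from an ambient isotopy of a toric compactification. It respects the toric boundary, the piecewise linear type and, for real families, complex conjugation. One step of the proof resembles Hersh's method of collapsing along parallel-like curves while stretching a collar. The curves are supplied by the strict convexity of $\ell^p$ norms.
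\end{abstract}

\maketitle

\section{Introduction}

We prove a conjecture of Viro on the topology of phase tropical varieties, with no restriction on the codimension. Let $T=(\CC^*)^n$, and let $\Arg(x)=(x_j/|x_j|)_j$ for $x\in T$. By a \emph{family} we mean a reduced closed subvariety $X\subseteq T\times\CC^*$ whose components all have dimension $d+1$ and dominate the last factor. Its fiber over $t$ is denoted $X_t$. Each $w\in\RR^n$ determines an initial degeneration $\inn_wX\subseteq T$. The \emph{phase tropical variety} of $X$ is
$$\TT X=\{\,e^{-w}\theta \mid w\in\RR^n,\ \theta\in\overline{\Arg(\inn_wX)}\,\}\subseteq T.$$
It consists of the tropicalization of $X$ with a closed coamoeba placed over each point.

\begin{conjecture}\label{conj}
If the tropicalization of $X$ is smooth, then $\TT X$ is a topological manifold, homeomorphic to $X_t$ for all sufficiently small $t>0$.
\end{conjecture}

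The proof is completed in Corollary~\ref{conj-cor}. Viro's conjecture \cite{Vi} is usually quoted for hypersurfaces, where these objects go back to Mikhalkin \cite{Mi}; we have stated it in arbitrary codimension. Kerr and Zharkov \cite{KZ} proved the hypersurface case by comparing regular CW decompositions of the two spaces, and Kim and Nisse \cite{KN} also proved the manifold property in that case. For a single pair of pants, an ambient isotopy was found by Zharkov \cite{Zh}, building on work with Ruddat \cite{RZ}.

In higher codimension the local models are complements of arbitrary complex hyperplane arrangements, and the cell decompositions of \cite{KZ} are not available. Nisse and Sottile \cite{NS} described the closed coamoebas. Elmaazouz and Helminck \cite{EH} recovered homotopy types from coamoebas of arrangement complements. Real loci are described by the patchworking theorems of Sturmfels \cite{St} and of Rau, Renaudineau and Shaw \cite{RRS}. To our knowledge, Conjecture~\ref{conj} has remained open in this generality.

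Our result is stronger than the conjecture. For $s>0$ put
$$H_s(x)=(|x_j|^{s-1}x_j)_j .$$
This homeomorphism of $T$ commutes with monomial maps, so it extends to every toric variety. Throughout the paper the parameters $s$ and $t$ are related by
$$t=e^{-1/s}.$$
We call $X$ \emph{locally linear} if each nonempty $\inn_wX$ is cut out by affine linear equations in independent characters of $T$. Families with smooth tropicalization are locally linear, and so are complete intersections with generic exponents of $t$. Every locally linear family has an \emph{admissible} smooth projective toric compactification $P\supseteq T$ (Definition~\ref{admissible-def} and Lemma~\ref{exists}). Bars will denote closures in $P$.

\begin{theorem}\label{main}
Let $X$ be locally linear and let $P$ be admissible for $X$. There are $s_0>0$ and an isotopy $\Phi_s:P\to P$, $0\le s\le s_0$, such that $\Phi_0$ is the identity, each $\Phi_s$ preserves every torus orbit, and
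$$\Phi_s\bigl(\overline{\TT X}\bigr)=H_s\bigl(\overline{X_t}\bigr)\qquad\text{for } 0<s\le s_0 .$$
The isotopy is definable in the real exponential field. If $X$ is defined over $\RR$, it may be chosen to commute with complex conjugation.
\end{theorem}

For instance, a generic complete intersection in $\CC\PP^n$ is ambient isotopic to its phase tropical model. Definability implies that the two are also PL homeomorphic. For complex surfaces and threefolds, the model therefore determines the diffeomorphism type.

One step of our argument resembles Hersh's proof of the Fomin--Shapiro conjecture \cite{He}. There a degenerate space is compared with a simplex through a series of collapses along parallel-like curves. Each collapse is joined to the identity by a path of homeomorphisms, and a collar is stretched to make up for what the collapse removes. The corresponding step here is the following criterion, whose terms are defined in Section~\ref{background}.

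\begin{theorem}\label{criterion}
Let $B$ be a compact definable set, and let $A_1,\dots,A_r$ be closed definable subsets of $B\times[0,1]$, with slices $A_j^s\subseteq B$. The following are equivalent.
\begin{enumerate}
\item Every point of $B$ has a neighborhood carrying a family of parallel-like curves.
\item There are $s_0>0$ and a definable isotopy $\Phi_s:B\to B$, $0\le s\le s_0$, with $\Phi_0$ the identity and $\Phi_s(A_j^0)=A_j^s$ for all $j$ and $s$.
\end{enumerate}
\end{theorem}

The first condition asks for no compatibility between the curves over different neighborhoods. This matters for us, since neighboring vertices of a tropical variety give unrelated families of curves.

Section~\ref{background} collects background. Section~\ref{criterion-section} deduces Theorem~\ref{criterion} from a collapsing lemma, which is proven in Section~\ref{collapse-section}. Section~\ref{monotone-section} contains the two inequalities that produce the curves, and Section~\ref{proof-section} proves Theorem~\ref{main}.

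\subsection{Proof overview}

The map $\Arg$ collapses $T$ along the parallel sets $\theta\cdot\RR_{>0}^n$. The maps $H_s$ join this collapse to the identity $H_1$, so they form an interpolating family in the sense of \cite{He}. The sets $H_s(X_t)$ converge to $\TT X$ as $s\to0$, and we must show that the topology does not change in the limit. The following example shows why it does not.

\begin{example}\label{disc}
Let $A\subseteq\CC^3$ be the plane $y_1+y_2+y_3=0$. Regard $\eta\in\CC^3$ as a triple of points of $\CC$. Then $\eta\in H_s(A)$ exactly when the function $u\mapsto\sum_j|\eta_j-u|^{1+1/s}$ has its minimum at $u=0$. The limit of $H_s(A)$ consists of the triples for which $0$ lies in the convex hull of the entries of largest modulus. This says that the smallest disc containing the triple is centered at $0$.

In either case, every triple has exactly one translate with the stated property. So all the sets $H_s(A)$, and also their limit, are graphs over $\CC^3/\CC(1,1,1)$. Fixing a point of this quotient and varying $s$ traces out one of our curves.
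\end{example}

In approximation theory, the passage from best $\ell^p$ approximations to a distinguished best uniform approximation is known as the P\'olya algorithm; see \cite{De}. We use the same phenomenon for an arbitrary affine subspace $A$. The map $H_s$ is the gradient of a strictly convex function, so orthogonal projection to the direction of $A$ is injective on $H_s(A)$. Lemma~\ref{limit-inj} shows that injectivity survives in the limit.

Near a point of $\TT X$, the variety $X_t$ differs from a linear space by an error of size $t^c$ for some fixed $c>0$. On a small enough neighborhood, the convexity of our function is at least $st^{\epsilon}$ with $\epsilon$ much smaller than $c$. The error is therefore harmless, and the sets $H_s(X_t)$ are again graphs. Theorem~\ref{criterion} then assembles the resulting curves into one isotopy.

\subsection{Potential further applications}

Example~\ref{disc} makes no use of the combinatorics of the arrangement. It would be interesting to know whether a version of the projection exists for matroids over the complex tropical hyperfield that are not realizable. One would also like to let $t$ run around a circle, so as to identify the monodromy up to isotopy. We do not treat either question here.

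Some restriction on the initial degenerations is necessary, and their smoothness is not enough. The constant family $X_t=\{1,2\}\subseteq\CC^*$ has $\TT X=\{1\}$.

\section{Background and terminology}\label{background}

\subsection{Background in tame topology}

\emph{Definable} means definable with parameters in the real exponential field, which is o-minimal by Wilkie's theorem \cite{Wi}. Semialgebraic sets are definable, as is the map $(x,s)\mapsto H_s(x)$. We use three standard facts.

\begin{enumerate}
\item[(T1)] A bounded definable function on $(0,1)$ has a limit at $0$ \cite{Cos}.
\item[(T2)] Let $f$ be a continuous definable function on a compact definable set $E$, and fix finitely many closed definable subsets of $E$. There are a finite simplicial complex $K$ and a definable homeomorphism $\tau:|K|\to E$ such that $f\circ\tau$ is affine on each simplex and each of the subsets is the image of a subcomplex \cite{Cos,Sh1}.
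\item[(T3)] Suppose a definable homeomorphism between compact polyhedra carries finitely many given subpolyhedra onto given subpolyhedra. Then some PL homeomorphism does the same. This is Shiota's o-minimal Hauptvermutung \cite{Sh1,Sh2}.
\end{enumerate}

The next definition takes its name from the one in \cite{He}.

\begin{definition}\label{parallel}
Let $B,A_1,\dots,A_r$ be as in Theorem~\ref{criterion}, and let $U\subseteq B$ be open and definable. A \emph{family of parallel-like curves} over $U$ is a definable homeomorphism $\kappa$ from some $U\times[0,\lambda)$ onto an open subset of $B\times[0,1]$ such that:
\begin{enumerate}
\item $\kappa(b,0)=(b,0)$, and $\kappa(b,u)\notin B\times\{0\}$ for $u>0$;
\item each curve $\kappa(\{b\}\times[0,\lambda))$ is contained in, or disjoint from, each $A_j$.
\end{enumerate}
\end{definition}

\subsection{Background in tropical geometry}

See \cite{MS} for the facts in this subsection. Let $I\subseteq\CC[x^{\pm1},t^{\pm1}]$ be an ideal and let $w\in\RR^n$. Give $x^at^b$ the weight $a\cdot w+b$. For $f\in I$, let $\inn_wf$ be the sum of the terms of lowest weight, evaluated at $t=1$. These polynomials generate an ideal $\inn_wI$. When $I$ is the ideal of $X$, the subscheme of $T$ which it defines is $\inn_wX$.

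If $w$ is rational with denominator $e$, then $\inn_wX$ is the special fiber of the flat family $u^{-ew}X_{u^e}$ over the $u$-line. It is empty or has pure dimension $d$. The set of $w$ for which it is nonempty is the \emph{tropicalization} of $X$. This carries natural weights, and it is \emph{smooth} if each of its stars is $GL_n(\mathbb Z)$-equivalent to the Bergman fan of a matroid with all weights equal to $1$.

Treating $t$ as one more variable and homogenizing gives a complete rational fan in $\RR^{n+1}$, the \emph{Gr\"obner fan} of $I$. For each of its cones there is a finite subset of $I$ whose initial forms are constant on the relative interior of the cone and generate the initial ideal there. In particular, every $w$ is a limit of rational points with the same initial degeneration.

\begin{definition}
A subscheme $Y$ of a torus $T'$ is \emph{linear} if $Y=\psi^{-1}(A)$ as schemes, for a surjective homomorphism $\psi:T'\to(\CC^*)^m$ and an affine subspace $A\subseteq\CC^m$. A family $X$ is \emph{locally linear} if every nonempty $\inn_wX$ is linear.
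\end{definition}

Linear schemes are smooth. By appending further characters to $\psi$, we may always take it to be an isogeny.

Let $P$ be a smooth projective toric variety with torus $T$. A $k$-dimensional cone $\delta$ of its fan gives a chart $\CC^k\times(\CC^*)^{n-k}$ with coordinates $(z,x)$, in which the orbit $O_\delta$ is $\{z=0\}$. Let $\overline X$ be the closure of $X$ in $P\times\CC^*$. Its ideal in this chart is $J=I\cap\CC[z,x^{\pm1},t^{\pm1}]$. Setting $z=0$ in $J$ gives an ideal $I^\delta$, which defines a subscheme $X^\delta$ of $O_\delta\times\CC^*$.

\begin{definition}\label{admissible-def}
The variety $P$ is \emph{admissible} for $X$ if, for all $\delta$ and $w$, the scheme $\inn_wX^\delta$ is empty or is contained in a linear subscheme of $O_\delta$ of codimension $n-d$.
\end{definition}

\section{A criterion for a degeneration to be an isotopy}\label{criterion-section}

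Two examples explain the hypotheses of Theorem~\ref{criterion}.

\begin{example}
Let $B=S^3$. Let $A^s$ be a round circle with a trefoil tied inside a ball of radius $s$, and let $A^0$ be the round circle. Then $A$ is a cylinder, but there is no ambient isotopy. So the curves must fill an open subset of $B\times[0,1]$, and not only of $A$.
\end{example}

\begin{example}
Let $B=[-1,1]$, and let $A$ be the closure of the graph of $s=b(2+\sin(1/b))$ for $0<b\le1/3$. Like any arc in the plane, $A$ can be straightened, so curves as in Definition~\ref{parallel} exist if definability is dropped. Yet the cardinalities of the slices $A^s$ are unbounded as $s\to0$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Given (2), the map $\kappa(b,u)=(\Phi_u(b),u)$ shows (1). Assume (1), and put
$$E=B\times[0,1],\qquad E^+=B\times[-1,1],\qquad A_j^+=A_j\cup(A_j^0\times[-1,0]).$$
Lemma~\ref{collapse} below gives a definable homeomorphism $E^+\to E$ which carries $A_j^+$ onto $A_j$ and $B\times\{-1\}$ onto $B\times\{0\}$. It thus provides a collar. What remains is to make the collar coordinate agree with the second coordinate $s$ of $E$.

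Apply (T2) to $s$ and to the subsets $B\times\{0\},A_1,\dots,A_r$. Identify $E$ with $|K|$, and let $K_0,K_1,\dots,K_r$ be the corresponding subcomplexes. Then $E^+$ is the polyhedron obtained by attaching $|K_0|\times[-1,0]$ to $|K|$. By (T3), the homeomorphism $E^+\to E$ may be taken to be PL.

Restrict it to the attached part and shift the interval. This gives a PL embedding $\gamma:|K_0|\times[0,1]\to|K|$ onto a neighborhood of $|K_0|$, with
$$\gamma^{-1}(|K_j|)=(|K_j|\cap|K_0|)\times[0,1]\qquad(1\le j\le r).$$
After precomposing with a homeomorphism of the first factor, we have $\gamma(b,0)=b$. Let $u:|K|\to[0,1]$ be the PL function which is the collar coordinate on the image of $\gamma$ and is $1$ elsewhere.

Subdivide $K$ so that both $u$ and $s$ are affine on simplices. Both have zero set $|K_0|$. Choose $s_0>0$ smaller than every positive value that either function takes at a vertex. Consider the simplices which meet $|K_0|$ without being contained in it. Star these, in order of decreasing dimension, at interior points where $u=s_0$. Separately, star them at interior points where $s=s_0$.

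The two subdivisions are canonically isomorphic. The isomorphism is a PL homeomorphism $\rho$ which fixes $|K_0|$ pointwise and preserves every simplex of $K$. It carries $\{u\le s_0\}$ onto $\{s\le s_0\}$. On the first set we have $s\circ\rho=u$, because both sides are affine on each new simplex and agree at its vertices. (This is the usual comparison of derived neighborhoods; see \cite{RS}.) Hence $\rho(\gamma(b,u))=(\Phi_u(b),u)$ for $u\le s_0$, where $\Phi$ is an isotopy as in (2).
\end{proof}

\section{A topological collapsing lemma}\label{collapse-section}

We remove the external collar $B\times[-1,0]$ in finitely many steps. Each step removes a region covered by parallel segments. Collapsing these segments to their endpoints is not injective, but prolonging them along a family of parallel-like curves leaves room to perform the same removal by a homeomorphism. This resembles the mechanism of \cite[Section 4]{He}. The partition of unity is used as in Connelly's proof of the collar theorem \cite{Con}.

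\begin{lemma}\label{collapse}
Assume condition (1) of Theorem~\ref{criterion}. There is a definable homeomorphism $E^+\to E$ which sends $(b,-1)$ to $(b,0)$ for every $b$ and carries each $A_j^+$ onto $A_j$.
\end{lemma}

\begin{proof}
Cover $B$ by open sets $U_1,\dots,U_N$ carrying families $\kappa_1,\dots,\kappa_N$. Choose $\lambda>0$ so that all of them are defined for $0\le u<2\lambda$. Extend $\kappa_i$ by the identity over $U_i\times[-1,0]$. By Definition~\ref{parallel}(1), the extension is a homeomorphism onto an open subset of $E^+$. By Definition~\ref{parallel}(2), each extended curve is contained in, or disjoint from, each $A_j^+$.

Choose a continuous definable partition of unity $\chi_1,\dots,\chi_N$ with $\supp\chi_i$ a compact subset of $U_i$. Put
$$a_i=-1+\chi_1+\dots+\chi_i,\qquad E_i=\{(b,u)\in E^+\mid u\ge a_i(b)\}.$$
Then $E_0=E^+$ and $E_N=E$. Since $a_{i-1}\le a_i\le0$, the $\kappa_i$-curve over $b$ meets $E_{i-1}$ in the parameters $u\ge a_{i-1}(b)$, and meets $E_i$ in the parameters $u\ge a_i(b)$.

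Define $g_i:E_{i-1}\to E_i$ on this curve to be the increasing affine bijection
$$[a_{i-1}(b),\lambda]\longrightarrow[a_i(b),\lambda].$$
Let $g_i$ be the identity at all other points. It is continuous on the open image of $\kappa_i$, and it is the identity outside the compact subset $\kappa_i(\supp\chi_i\times[-1,\lambda])$ of that image. So it is a continuous bijection of compact Hausdorff spaces, hence a homeomorphism.

Each $g_i$ is definable and preserves membership in each $A_j^+$. It sends $(b,a_{i-1}(b))$ to $(b,a_i(b))$. The composition $g_N\circ\dots\circ g_1$ therefore has the required properties.
\end{proof}

\section{Monotonicity lemmas}\label{monotone-section}

Give $\CC^m$ the real inner product $\langle y,y'\rangle=\operatorname{Re}\sum y_j\overline{y'_j}$. Fix a complex subspace $V$, and let $p$ and $q$ be the orthogonal projections onto $V$ and $V^\perp$. Fix an affine subspace $A=a+V$ with $a\in V^\perp$, a point $\omega\in(S^1)^m$, and constants $0<\epsilon<1$ and $c>2\epsilon$. Put
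$$D_t=\{\,y\in\CC^m\mid t^{\epsilon}<|y_j|<t^{-\epsilon}\text{ and }|\arg(y_j/\omega_j)|<\epsilon\text{ for all }j\,\}.$$
The set $H_s(D_t)=D_{1/e}$ does not depend on $s$. Since $\cos\epsilon>1/2$, every point of the convex hull of $D_t$ satisfies $\frac12t^\epsilon\le|y_j|\le t^{-\epsilon}$.

\begin{lemma}\label{finite-inj}
The following holds for all sufficiently small $s>0$. If $y,y'\in D_t$ satisfy $|q(y-y')|\le t^c|y-y'|$ and $p(H_sy)=p(H_sy')$, then $y=y'$.
\end{lemma}

\begin{proof}
The derivative of $H_s$ is symmetric. In the $j$-th coordinate it has eigenvalue $s|y_j|^{s-1}$ in the radial direction and $|y_j|^{s-1}$ in the angular direction. For $s\le1$, on the convex hull of $D_t$, these eigenvalues lie between $st^\epsilon$ and $2t^{-\epsilon}$. Put $v=H_sy-H_sy'$. Integrating along the segment from $y'$ to $y$ gives
$$\langle v,y-y'\rangle\ge st^\epsilon|y-y'|^2,\qquad |v|\le2t^{-\epsilon}|y-y'| .$$
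Since $v\in V^\perp$, we also have
$$\langle v,y-y'\rangle=\langle v,q(y-y')\rangle\le2t^{c-\epsilon}|y-y'|^2 .$$
If $y\ne y'$, it follows that $s\le2e^{-(c-2\epsilon)/s}$. This is false for small $s$.
\end{proof}

The lower bound just used degenerates as $s\to0$, so the limit needs a separate argument. We compare the two points one coordinate at a time.

\begin{lemma}\label{limit-inj}
For all small $s>0$, let $y(s),y'(s)\in D_t$ be points within distance $t^c$ of $A$. Suppose that $H_sy(s)\to\eta$ and $H_sy'(s)\to\eta'$ as $s\to0$. If $p(\eta)=p(\eta')$, then $\eta=\eta'$.
\end{lemma}

\begin{proof}
All coordinates of $\eta$ and $\eta'$ are nonzero. We have $y_j/|y_j|\to\eta_j/|\eta_j|$, and likewise for $y'$. We claim that whenever $\eta_j\ne\eta_j'$, there is $c_j>0$ with
\begin{equation}\label{coordinate}
\langle y_j-y'_j,\eta_j-\eta'_j\rangle\ge c_jt^\epsilon\qquad\text{for all small }s.
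\end{equation}

Suppose first that $|\eta_j|>|\eta'_j|$. Then
$$|y'_j|/|y_j|=\bigl(|(H_sy')_j|/|(H_sy)_j|\bigr)^{1/s}\longrightarrow0 ,$$
so $(y_j-y'_j)/|y_j|\to\eta_j/|\eta_j|$. Since $\langle\eta_j,\eta_j-\eta'_j\rangle>0$ and $|y_j|>t^\epsilon$, we obtain \eqref{coordinate}. The case $|\eta_j|<|\eta_j'|$ is symmetric.

Suppose next that $|\eta_j|=|\eta'_j|$. Then
$$\langle\eta_j,\eta_j-\eta'_j\rangle=\langle-\eta'_j,\eta_j-\eta'_j\rangle=\tfrac12|\eta_j-\eta_j'|^2>0 .$$
So each of $y_j$ and $-y'_j$ contributes at least a positive multiple of $t^\epsilon$ to the left side of \eqref{coordinate}. This proves the claim.

If $\eta\ne\eta'$, summing over $j$ shows that $\langle y-y',\eta-\eta'\rangle$ is at least a positive multiple of $t^\epsilon$. But $\eta-\eta'\in V^\perp$, so
$$\langle y-y',\eta-\eta'\rangle=\langle q(y-y'),\eta-\eta'\rangle\le2t^c|\eta-\eta'| .$$
This is a contradiction, because $c>\epsilon$.
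\end{proof}

\section{Proof of Viro's conjecture in every codimension}\label{proof-section}

We first check that the hypotheses of Theorem~\ref{main} hold in the cases of interest. Then we construct the curves, and finally we apply Theorem~\ref{criterion}.

\subsection{Locally linear families and their compactifications}

The first lemma is essentially contained in \cite{KP,KS}. We recall the argument.

\begin{lemma}\label{smooth-linear}
A family with smooth tropicalization is locally linear.
\end{lemma}

\begin{proof}
Let $Y=\inn_wX$ be nonempty. We may assume that $w$ is rational. The weighted tropicalization of $Y$ is the star at $w$, which after a monomial change of coordinates is a Bergman fan with weights $1$. The degree of the closure in $\PP^n$ of the cycle of $Y$ is determined by this weighted fan, and equals $1$ \cite{KP}. So $Y$ is irreducible and generically reduced, and its reduction is linear.

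Now $Y$ is the special fiber of a flat family over a smooth curve, with reduced total space. The total space is regular at the generic point of $Y$, so only one of its components meets $Y$. Hironaka's lemma \cite[Lemma III.9.12]{Ha} says that in this situation a generically reduced fiber with normal reduction is reduced.
\end{proof}

\begin{example}\label{ci}
Let $f_i=\sum_{a}c_{i,a}t^{\nu_i(a)}x^a$ for $1\le i\le r$, with finite supports and nonzero coefficients. Take the integers $\nu_i(a)$ generic, so that for every $w$ the supports of the $\inn_wf_i$ are the vertex sets of simplices with linearly independent direction spaces. Let $X$ be the union of the components of $\{f_1=\dots=f_r=0\}$ which dominate the $t$-line.

Divide each $\inn_wf_i$ by one of its monomials. The resulting equations are affine linear in independent characters, and different equations involve different characters. So they define the empty set or a linear scheme $Y$ of codimension $r$. For rational $w$, the rescaled equations $f_i=0$ define a scheme which is smooth over the $u$-line along $Y$. Hence $\inn_wX=Y$, and $X$ is locally linear.

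If each Newton polytope is a dilate of the standard simplex, then $\CC\PP^n$ is admissible. Indeed, the restrictions of the homogenized $f_i$ to a coordinate stratum lie in $I^\delta$ and have the same genericity.
\end{example}

\begin{lemma}\label{exists}
Every locally linear family has an admissible toric compactification.
\end{lemma}

\begin{proof}
Choose a smooth projective fan refining the intersection of the Gr\"obner fan of $I$ with $\RR^n\times\{0\}$. Fix one of its cones $\delta$, with chart $(z,x)$, and let $v$ lie in the relative interior of $\delta$. We claim that the initial ideal of $I$ for the weight $(v,0)$ is generated by $I^\delta$.

If $f\in J$ and $f|_{z=0}\ne0$, then $f|_{z=0}$ is the initial form of $f$. This gives one inclusion. For the other, take elements $f\in I$ whose initial forms generate the initial ideal and do not change as $v$ moves in the relative interior of $\delta$. Such an initial form is $z^bf_0(x,t)$ for a single exponent $b$. The $z$-exponent of any other term of $f$ is different from $b$ and coordinatewise at least $b$, since it has larger weight for every positive $v$. Hence $z^{-b}f\in J$ and $f_0\in I^\delta$, proving the claim.

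Taking a further initial ideal, we obtain
$$\inn_{(0,w)+Rv}X=(\CC^*)^k\times\inn_wX^\delta\qquad\text{for }R\gg0 .$$
If this is nonempty, it is a linear scheme $\psi^{-1}(A)$ of codimension $n-d$, invariant under $T_\delta=(\CC^*)^k$. It remains to write its equations in characters which are trivial on $T_\delta$.

Let $\psi_1,\dots,\psi_m$ be the components of $\psi$, and put $\psi_0=1$. The span of $\{1\}\times A$ in $\CC^{m+1}$ is invariant under the diagonal action of $T_\delta$ through $\psi_0,\dots,\psi_m$. It is therefore the direct sum of its intersections with the weight spaces, which are blocks of coordinates. So it is defined by linear equations each involving a single block. Choose one character in each block, and divide the others in that block by it. The resulting ratios are independent and trivial on $T_\delta$, and the equations are affine linear in them.
\end{proof}

\subsection{Constructing the curves}

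From now on, $X$ is locally linear and $P$ is admissible. We view $P$ as a compact semialgebraic set. Write $\overline X_t$ for the fiber of $\overline X$ over $t$, which has pure dimension $d$. Put $Z_s=H_s(\overline X_t)$ for $0<s\le1$. Let $Z\subseteq P\times[0,1]$ be the closure of the union of the sets $Z_s\times\{s\}$, and let $Z_0$ be its slice at $0$.

The set $Z$ is definable. Applying (T1) to the distance from a point to $Z_s$ gives
\begin{equation}\label{limit}
\operatorname{dist}(\zeta,Z_s)\longrightarrow0\quad\text{as }s\to0,\qquad\text{for every }\zeta\in Z_0 .
\end{equation}

\begin{lemma}\label{normal-form}
Let $\zeta\in Z_0\cap O_\delta$, and put $k=\dim\delta$ and $m=n-k$. There are data $A,\omega,\epsilon,c$ as in Section~\ref{monotone-section} with $\dim A=d-k$, a constant $R>0$, and a semialgebraic chart
$$\Omega\cong\{\xi\in\CC^k\mid|\xi_i|<e^{-R}\}\times D_{1/e}$$
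on $P$ around $\zeta$, with the following properties. The orbit containing a point $(\xi,\eta)$ depends only on which $\xi_i$ vanish. For all small $s>0$, the set $Z_s\cap\Omega$ is a topological manifold of dimension $2d$, and each of its points has the form $(H_sz,H_sy)$ with
\begin{equation}\label{equation}
q(y)=a+G_t(z,y).
\end{equation}
Here $G_t$ is holomorphic and satisfies $|G_t|\le t^c$ and $\|\partial_yG_t\|\le t^c$ whenever $|z_i|<t^R$ and $y$ lies in the convex hull of $D_t$.
\end{lemma}

\begin{proof}
In the chart of $\delta$, write $\zeta=(0,e^{-w}\theta)$ with $\theta\in(S^1)^m$. Suppose first that $\inn_wX^\delta$ is nonempty. Choose an isogeny $\psi$ and an affine subspace $A$ of codimension $n-d$ with $\inn_wX^\delta\subseteq\psi^{-1}(A)$. Put $\omega=\psi(\theta)$. On a product of narrow sectors around $\omega$, the map $\psi$ has an inverse branch sending $\omega$ to $\theta$. This branch is given by monomials with rational exponents.

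Near $\zeta$ we use the chart $(z,x)\mapsto(z,\psi(e^wx))$. On $\overline X_t$ we use the coordinates $z$ and $y=\psi(t^{-w}x)$. We have $H_s(t^w)=e^{-w}$, and $H_s$ commutes with $\psi$. So $H_s$ sends the point with coordinates $(z,y)$ to the point $(H_sz,H_sy)$ of the chart.

Let $\ell(y)$ be a component of $q(y)-a$ in a basis of $V^\perp$. Then $\ell\circ\psi\in\inn_wI^\delta$, so
$$\ell\circ\psi=\sum_ih_i\,\inn_w(f_i|_{z=0})$$
for some Laurent polynomials $h_i$ and some $f_i\in J$. Let $b_i$ be the lowest weight occurring in $f_i|_{z=0}$. The function
$$\sum_ih_i(t^{-w}x)\,t^{-b_i}f_i(z,x,t)$$
vanishes on $\overline X_t$. It equals $\ell(y)$ plus finitely many constant multiples of monomials $t^\beta z^\mu y^\nu$. In each of them $\mu\in\mathbb Z_{\ge0}^k$, and either $\mu\ne0$ or $\beta>0$. This gives \eqref{equation}.

Choose $c>0$ so that $\beta\ge2c$ for the terms with $\mu=0$. Then choose $R>0$ so that $\beta+R\ge2c$ for the other terms. Finally choose $\epsilon<\min(1,c/2)$ so small that the inverse branch is defined and $\epsilon(1+\sum_j|\nu_j|)\le c/2$ for every term. On the stated region, each term and its $y$-derivatives are $O(t^{3c/2})$. This gives the bounds on $G_t$ for small $t$.

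By the derivative bound, \eqref{equation} defines a complex manifold of dimension $d$. The part of $\overline X_t$ in our region is a closed analytic subset of it, of pure dimension $d$. It is therefore a union of connected components, and so is a manifold.

If $\inn_wX^\delta$ were empty, we could run the same argument with $\psi$ the identity and $\ell=1$. It would give $1\le t^c$ at every point of $Z_s\cap\Omega$ for small $s$. This contradicts \eqref{limit}.
\end{proof}

\begin{proposition}\label{curves}
Consider the subsets $Z$ and $\overline{O_\delta}\times[0,1]$ of $P\times[0,1]$, for all cones $\delta$. Every point $\zeta\in P$ has a neighborhood carrying a family of parallel-like curves for these subsets.
\end{proposition}

\begin{proof}
If $\zeta\notin Z_0$, use short vertical segments over a small neighborhood of $\zeta$. Let $\zeta\in Z_0$, and take the chart of Lemma~\ref{normal-form}. Write its points as $(b,v)$, where
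$$b=(\xi,p(\eta))\in\CC^k\times V\cong\CC^d,\qquad v=q(\eta)\in V^\perp .$$

We first show that $(b,v)\mapsto b$ is injective on $Z_s\cap\Omega$ for all small $s\ge0$. Let $s>0$. Two points with the same $b$ have the same $z$, so \eqref{equation} gives $|q(y-y')|\le t^c|y-y'|$. They coincide by Lemma~\ref{finite-inj}. Now let $s=0$. By \eqref{limit}, two points of $Z_0\cap\Omega$ are limits of points of $Z_s\cap\Omega$ chosen for all small $s$. By \eqref{equation}, the corresponding $y(s)$ and $y'(s)$ are within $t^c$ of $A$. If the two points have the same $b$, they coincide by Lemma~\ref{limit-inj}.

Write $\zeta=(b_0,v_0)$. Choose a small closed ball $B''\subseteq V^\perp$ centered at $v_0$. By injectivity, $Z_0$ misses $\{b_0\}\times\partial B''$. Since $Z$ is closed, there are an open ball $B'$ centered at $b_0$ and a number $\lambda>0$ such that $B'\times B''\subseteq\Omega$ and
$$Z_s\cap(B'\times\partial B'')=\emptyset\qquad\text{for }0\le s<\lambda .$$
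After decreasing $\lambda$, the set $Z_s\cap(B'\times B'')$ is a nonempty $2d$-manifold for $0<s<\lambda$, by \eqref{limit}. Its projection to $B'$ is injective, hence open by invariance of domain. The projection is also closed, because $B''$ is compact. So it is onto $B'$. Passing to the limit shows that it is onto for $s=0$ as well.

Thus $Z\cap(B'\times B''\times[0,\lambda))$ is the graph of a definable map
$$g:B'\times[0,\lambda)\longrightarrow\operatorname{int}B'' .$$
This map has closed graph and takes values in a compact set, so it is continuous. Put
$$\kappa(b,v,s)=\bigl(b,\ v+g(b,s)-g(b,0),\ s\bigr).$$
This is a definable homeomorphism of $B'\times V^\perp\times[0,\lambda)$. Restrict it to a small ball about $\zeta$ and decrease $\lambda$, so that its image lies in $B'\times\operatorname{int}B''\times[0,\lambda)$.

The curve starting at $(b,v)$ lies in $Z$ if $v=g(b,0)$, and it misses $Z$ otherwise. The coordinate $\xi$ is constant along the curve, so the curve stays in one orbit. Hence $\kappa$ satisfies Definition~\ref{parallel}.
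\end{proof}

The next lemma identifies the limit. Descriptions of this kind are familiar from \cite{Mi,NS}.

\begin{lemma}\label{identify}
We have $Z_0\cap T=\TT X$ and $Z_0=\overline{\TT X}$. For small $t>0$, the fiber $\overline X_t$ is a complex manifold and is the closure of $X_t$.
\end{lemma}

\begin{proof}
Let $e^{-w}\theta\in Z_0\cap T$. In Lemma~\ref{normal-form} we may take $\inn_wX=\psi^{-1}(A)$. By \eqref{limit}, there are points $y(s)\in D_t$ within $t^c$ of $A$ such that $\Arg y(s)\to\psi(\theta)$. Let $y^*(s)$ be the nearest point of $A$. Since $|y_j|>t^\epsilon$, we have $y_j^*/y_j\to1$. Applying the inverse branch of $\psi$ to $y^*(s)$ gives points of $\inn_wX$ whose arguments tend to $\theta$. Thus $e^{-w}\theta\in\TT X$.

Conversely, let $x\in\inn_wX$ with $w$ rational of denominator $e$. The flat family $u^{-ew}X_{u^e}$ has smooth special fiber, so it has a local holomorphic section $x(u)$ through $x$. Then $t^wx(t^{1/e})\in X_t$, and the image of this point under $H_s$ tends to $\exp(-w)\Arg x$. Since $Z_0$ is closed, we may pass to the closure of the coamoeba and then to irrational $w$. So $\TT X\subseteq Z_0$.

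Finally, finitely many of the charts $B'\times\operatorname{int}B''$ above cover $Z_s$ for all small $s\ge0$. In each of them $Z_s$ is a graph over $B'$, and the points with all $\xi_i\ne0$ are dense in this graph. So $Z_s\cap T$ is dense in $Z_s$. That $\overline X_t$ is a complex manifold in these charts was shown in Lemma~\ref{normal-form}.
\end{proof}

\subsection{The isotopy and its consequences}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{curves} and Theorem~\ref{criterion}, there is a definable isotopy $\Phi_s$ of $P$ with $\Phi_0$ the identity and $\Phi_s(Z_0)=Z_s$. It preserves each orbit closure, and hence each orbit. By Lemma~\ref{identify}, it has the stated properties.

Suppose now that $X$ is real, and let $\sigma$ be complex conjugation on $P$. It preserves $Z$ and every orbit. Embed $P$ semialgebraically in a space $\RR^i\times\RR^j$ on which $\sigma$ acts by $(u,v)\mapsto(u,-v)$. The map $(u,v)\mapsto(u,v\otimes v)$ then realizes $P/\sigma$ as a compact semialgebraic set. We check that the curves of Proposition~\ref{curves} descend to it.

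If $\sigma\zeta\ne\zeta$, shrink $\kappa$ until its image is disjoint from the conjugate image. If $\sigma\zeta=\zeta\notin Z_0$, take vertical segments over an invariant neighborhood. Suppose that $\sigma\zeta=\zeta\in Z_0$. Then $\theta$ and $\omega$ are real, and $\inn_wX^\delta$ is invariant under conjugation.

The scheme $X^\delta$ is cut out of $\overline X$ by $k$ equations, so the nonempty scheme $\inn_wX^\delta$ has dimension at least $d-k=\dim A$. Its image under $\psi$ is therefore Zariski dense in $A$, and $A$ is invariant. Hence the chart and the projections $p$ and $q$ commute with conjugation. So does $g$, since it is determined by its graph, and so does $\kappa$. In particular, each curve lies in the fixed locus or misses it.

We may now apply Theorem~\ref{criterion} to $P/\sigma$, using the images of $Z$, of the sets $\overline{O_\delta}\times[0,1]$, and of $P(\RR)\times[0,1]$. Away from the image of $P(\RR)$, lift the resulting isotopy to the double cover, starting from the identity. By uniqueness of lifts, the result commutes with $\sigma$. It extends continuously over $P(\RR)$, because the quotient map is closed and has one-point fibers there. Off $P(\RR)$, its graph is a union of connected components of a definable set, so it is definable. The lifted isotopy preserves the orbits and carries $Z_0$ to $Z_s$, since these sets are invariant under $\sigma$.
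\end{proof}

\begin{corollary}\label{conj-cor}
Let $X$ be locally linear. Then $\TT X$ is a locally flat topological submanifold of $T$, ambient isotopic to $X_t$ for all small $t>0$. In particular, Conjecture~\ref{conj} holds, and its conclusion also holds for the complete intersections of Example~\ref{ci}.
\end{corollary}

\begin{proof}
Choose $P$ by Lemma~\ref{exists}. The map $\Phi_s^{-1}\circ H_s$ restricts to a homeomorphism of $T$ which is isotopic to the identity. By Theorem~\ref{main} and Lemma~\ref{identify}, it carries the complex submanifold $X_t$ onto $\TT X$. The last sentence follows from Lemma~\ref{smooth-linear} and Example~\ref{ci}.
\end{proof}

\begin{corollary}
In the setting of Theorem~\ref{main}, every definable triangulation of $\overline{\TT X}$ is PL homeomorphic to a smooth triangulation of $\overline{X_t}$, for small $t>0$. If $d\le3$, then $\overline{\TT X}$ determines the diffeomorphism type of $\overline{X_t}$.
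\end{corollary}

\begin{proof}
The compact manifold $\overline{X_t}$ has a smooth triangulation which is semialgebraic. To obtain one, take a fine secant approximation to any smooth triangulation and project it back along a semialgebraic tubular neighborhood. The homeomorphism $\Phi_s^{-1}\circ H_s$ is definable, so (T3) gives the first statement. The second follows because a PL manifold of dimension at most $6$ has a unique smoothing up to diffeomorphism.
\end{proof}

\end{document}
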